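\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{que}[thm]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\ka}{\varkappa}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\renewcommand{\le}{\leqslant}
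\renewcommand{\ge}{\geqslant}

\title[On multiplicative commutators]{On multiplicative commutators and other
factorizations of invertible operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the problem of Brown and Pearcy on multiplicative commutators. We
prove, for an invertible operator~$T$ on a separable infinite-dimensional
Hilbert space, that (1)~$T$ has the form $ABA^{-1}B^{-1}$ if and only if it is
not a compact perturbation of a scalar of modulus different from~$1$; (2)~the
same condition describes the products of four involutions; (3)~$T$ is always a
product of five involutions and a product of five positive operators. Examples
show that five cannot be replaced by four in either case. The results extend to
all infinite-dimensional von Neumann factors. In particular, an invertible
element of a $\mathrm{II}_1$ factor is a single commutator if and only if its
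Fuglede--Kadison determinant equals~$1$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intr}

We study the equation $T=ABA^{-1}B^{-1}$ in the group of invertible operators on
a complex Hilbert space and, more generally, in the group of invertible elements
of a von Neumann factor. The investigation of this equation in infinite
dimensions goes back to Brown and Pearcy \cite{BP66}. There is an obstruction to
its solvability, which comes from the distortion of the centre of the Heisenberg
group. We show that in an infinite factor there is no other obstruction. The
argument also gives the exact number of factors in several classical
factorization problems.

\subsection*{The Brown--Pearcy problem}
Throughout the article a \emph{commutator} is an element of the form
$[A,B]:=ABA^{-1}B^{-1}$ and an \emph{involution} is an element~$S$ with $S^2=1$.
An element~$N$ is \emph{unipotent} if $N-1$ is nilpotent, and
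\emph{$2$-unipotent} if $(N-1)^2=0$.

Let $H$ be a separable infinite-dimensional Hilbert space. In 1965 Brown and
Pearcy proved that an operator on~$H$ can be written as $AB-BA$ unless it is a
compact perturbation of a non-zero scalar \cite{BP65}. A year later they turned
to the multiplicative question: \emph{which invertible operators are
commutators?} They showed that $\la+K$, where $K$ is compact and $|\la|\ne1$, is
not a commutator, answered the question for normal operators and proved that
every invertible operator is a product of two commutators \cite{BP66}. The
general case was left open and, to the best of our knowledge, has remained so.

A similar gap is present in neighbouring problems; see the survey~\cite{Wu89}.
Every invertible operator on~$H$ is known to be a product of seven involutions
(Radjavi \cite{Ra81}), of six $2$-unipotents (Fong and Sourour \cite{FS86}) and
of seven positive operators (Phillips \cite{Ph95}). For a factor of type
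$\mathrm{II}_1$, Fack and de~la~Harpe \cite{FH80} proved that an invertible
element of determinant~$1$ is a product of finitely many commutators; see
\cite{HS84} for $C^*$-algebras. The recent advances on single commutators in
\cite{Li26,SWZ26,Wa26} concern the additive equation, and we do not use them.

\subsection*{Distortion of the centre}
The obstruction is related to an idea from Aristov's work on holomorphic duality
\cite{Ar}. A homomorphism from a compactly generated group to the group of
invertible elements of a Banach algebra grows at most exponentially with respect
to the word length. For this reason a holomorphic homomorphism kills every
distorted copy of~$\CC^\times$; cf.\ \cite[Proposition~5.1]{Ar}. The basic
example \cite[Example~1.4]{Ar} is the central extension of~$\Z^2$ by
$\CC^\times$ in which the commutator of the two generators is the number~$e$.
This is exactly the relation that Brown and Pearcy exclude in the Calkin
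algebra.

We apply this idea to group equations with a scalar right-hand side. For a
scalar of modulus different from~$1$, such an equation can be solved in
operators if and only if the corresponding central element is undistorted
(Proposition~\ref{dist}). It is distorted both for one commutator and for four
involutions. Our main task is to show that the two problems have the same answer and that a
fifth involution removes the obstruction, for
an arbitrary right-hand side.

\subsection*{Main results}
Let $M$ be an infinite-dimensional von Neumann factor. So $M$ is either of type
$\mathrm{II}_1$ or \emph{infinite}, i.e., of type $\mathrm{I}_\infty$,
$\mathrm{II}_\infty$ or $\mathrm{III}$. No separability is assumed. Denote by
$\GL(M)$ the group of invertible elements and by~$J$ the largest proper
two-sided ideal of~$M$. Thus $J=0$ in type $\mathrm{II}_1$, while for
$M=\cB(H)$ it is the ideal of compact operators. Elements of $\CC1+J$ are called
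\emph{thin}. In type $\mathrm{II}_1$ we denote by~$\tau$ the normalized trace,
by $\De(T)=\exp\tau(\log|T|)$ the Fuglede--Kadison determinant, and by $\SL(M)$
the kernel of~$\De$ in $\GL(M)$. When $M$ is infinite, we put $\SL(M):=\GL(M)$.

\begin{thm}\label{main1}
Let $M$ be an infinite-dimensional factor and $T\in\GL(M)$. Then the following
three conditions are equivalent.
\begin{enumerate}
\item[(i)] $T$ is a commutator in $\GL(M)$.
\item[(ii)] $T$ is a product of four involutions.
\item[(iii)] If $M$ is of type $\mathrm{II}_1$, then $\De(T)=1$; if $M$ is
infinite, then $T-\la\notin J$ for every $\la\in\CC$ with $|\la|\ne1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $M$ be an infinite-dimensional factor.

\emph{(A)} Every element of $\GL(M)$ is a product of five positive invertible
elements.

\emph{(B)} Every element of $\SL(M)$ is a product of five involutions, a product
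of five $2$-unipotents and a product of three unipotents.

\emph{(C)} If $M$ is infinite, then none of these four numbers can be lowered.
\end{thm}

The necessity of~(iii) is obtained from distortion in \S\,\ref{sec:dist}. The
sufficiency needs other tools and splits into two cases. A non-thin element of
$\SL(M)$ is similar to the product of a lower and an upper unitriangular block
matrix (Theorem~\ref{LU}). This is an infinite-dimensional form of Sourour's
theorem on non-scalar matrices \cite{So86}, and we draw consequences from it in
the way he does. For thin elements we perturb a unitary representation of the
Heisenberg group (Proposition~\ref{thin}).

Several ingredients are borrowed. The passage through companion matrices in
\S\,\ref{sec:piv} is due to Vaserstein and Wheland \cite{VW90}. The telescoping
over a sequence of corners in Lemma~\ref{width} follows the pattern of
\cite{HK58} and \cite{FH80}. Lemma~\ref{exc} is a form of excision of pure
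states \cite{AAP86}, and the Appendix uses the method of Friedrichs, which was
applied to shifts by Freeman \cite{Fr65}. We prove all of them in the form
required here.

\subsection*{A question}
One commutator and four involutions correspond to Euclidean orbifolds, whereas
two commutators and five involutions correspond to hyperbolic ones. We do not
know whether hyperbolicity is sufficient for cone points of other orders.

\begin{que}
Let $m_1,\dots,m_r\ge2$ and $\sum_j(1-1/m_j)>2$. Is every invertible operator
on~$H$ a product $S_1\cdots S_r$ with $S_j^{m_j}=1$ for all~$j$?
\end{que}

\section{Distorted central elements}
\label{sec:dist}

All Banach algebras are complex and unital with $\|1\|=1$. Let $G$ be a finitely
generated group and $\ell$ the word length with respect to a finite symmetric
generating set. Recall that $z\in G$ is \emph{undistorted} if there is $c>0$
such that $\ell(z^k)\ge c|k|$ for all $k\in\Z$. The following elementary
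proposition is a discrete counterpart of \cite[Proposition~5.1]{Ar}, together
with a converse.

\begin{pr}\label{dist}
Let $z$ be a central element of a finitely generated group~$G$ and let
$\la\in\CC^\times$, $|\la|\ne1$. There exist a Banach algebra~$R$ and a
homomorphism $\pi\colon G\to\GL(R)$ with $\pi(z)=\la1$ if and only if $z$ is
undistorted. In this case $\pi$ can be chosen to be a representation on a
Hilbert space.
\end{pr}
\begin{proof}
If $\pi$ exists, then $\|\pi(g)\|\le e^{C\ell(g)}$ for some $C>0$ and all~$g$.
Taking $g=z^{\pm k}$ we get $|k|\,\bigl|\log|\la|\bigr|\le C\ell(z^k)$.

Conversely, let $\ell(z^k)\ge c|k|$. Take $C$ with
$Cc\ge\bigl|\log|\la|\bigr|$ and consider the weight
$$
w(g):=\inf_{k\in\Z}|\la|^{-k}e^{C\ell(gz^k)}.
$$
Then $w(g)\ge e^{-C\ell(g)}$, $w(gz)=|\la|w(g)$ and $w(sg)\le e^{C\ell(s)}w(g)$.
So $G$ acts by bounded left translations on the Hilbert space of functions~$f$
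such that $f(gz)=\la^{-1}f(g)$ and $|f|w\in\ell^2(G/\langle z\rangle)$. This
space is non-zero because $z$ has infinite order, and $z$ acts on it as~$\la$.
\end{proof}

\begin{co}\label{nec}
If a scalar $\la$ is a commutator or a product of four involutions in a Banach
algebra, then $|\la|=1$.
\end{co}
\begin{proof}
If $[A,B]=\la$, then $[A^k,B^k]=\la^{k^2}$. Hence $\ell(\la^{k^2})\le4k$ in the
group generated by $A$ and~$B$, and Proposition~\ref{dist} gives $|\la|=1$.

Let $S_1S_2S_3S_4=\la$ with $S_j^2=1$. Put $X:=S_1S_2=\la S_4S_3$. Then
$S_2XS_2=X^{-1}$ and $S_3XS_3=\la^2X^{-1}$. Therefore $[S_2S_3,X]=\la^2$, and
the first case applies.
\end{proof}

\section{Pivots of matrices over a Banach algebra}
\label{sec:piv}

In this section $R$ is a Banach algebra. Matrices act on the right $R$-module of
columns. Its standard basis is denoted by $\ee_1,\dots,\ee_n$ and the matrix
units by~$E_{ij}$.

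\begin{df}
Let $T\in\GL_n(R)$ and $v_1,\dots,v_n\in\GL(R)$. We write
$T\approx(v_1,\dots,v_n)$ if $T$ is similar in $\GL_n(R)$ to
$L\diag(v_1,\dots,v_n)U$, where $L$ is lower and $U$ is upper unitriangular. The
elements $v_i$ are called \emph{pivots}.
\end{df}

Recall that if $T_{11}$ is invertible, then
$$
T=\begin{pmatrix}1&0\\ *&1\end{pmatrix}
\begin{pmatrix}T_{11}&0\\0&T^\sharp\end{pmatrix}
\begin{pmatrix}1&*\\0&1\end{pmatrix},
$$
where $T^\sharp\in\GL_{n-1}(R)$ is the Schur complement. The lower right block
of $T^{-1}$ equals $(T^\sharp)^{-1}$. Conjugating by matrices of the form
$\diag(1,g)$ we see that
\begin{equation}\label{schur}
T^\sharp\approx(v_2,\dots,v_n)\quad\Longrightarrow\quad
T\approx(T_{11},v_2,\dots,v_n).
\end{equation}

By a \emph{companion matrix} we mean $C\in\GL_n(R)$ such that
$C\ee_i=\ee_{i+1}$ for $i<n$. The element $\de(C):=(-1)^{n-1}C_{1n}$ is then
invertible. For the next three lemmas cf.~\cite{VW90}.

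\begin{lm}\label{comp}
If $C$ is a companion matrix and $\de(C)=c_1\cdots c_n$ with $c_i\in\GL(R)$,
then $C\approx(c_1,\dots,c_n)$.
\end{lm}
\begin{proof}
The case $n=1$ is trivial. Let $n\ge2$ and let $a_1,\dots,a_n$ be the entries of
the last column of~$C$. Put $E:=1+c_1E_{12}$. The first two rows of $EC$ are
$$
(c_1,0,\dots,0,a_1+c_1a_2)\quad\text{and}\quad(1,0,\dots,0,a_2),
$$
and the other rows are those of~$C$. Hence $(EC)^\sharp$ is the companion matrix
with last column $-c_1^{-1}a_1,a_3,\dots,a_n$, and so
$\de((EC)^\sharp)=c_2\cdots c_n$. Right multiplication by $E^{-1}$ changes
neither the $(1,1)$ entry nor the Schur complement. It remains to apply
induction and \eqref{schur} to $ECE^{-1}$.
\end{proof}

\begin{lm}\label{twocomp}
If $T\approx(v_1,\dots,v_n)$ and $v_n\cdots v_1=gg'$ with $g,g'\in\GL(R)$, then
$T=XX'$, where $X$ and $X'$ are similar to companion matrices $C$ and $C'$ with
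$\de(C)=g$ and $\de(C')=g'$.
\end{lm}
\begin{proof}
We can assume that $T=LV$, where $L$ is lower unitriangular and $V$ is upper
triangular with diagonal $v_1,\dots,v_n$. Put $b:=(-1)^{n-1}g^{-1}$ and let $P$
be the companion matrix with $P\ee_n=\ee_1b$. Then $T=(LP^{-1})(PV)$.

Put $x_i:=(PV)^{i-1}\ee_1$. By induction,
$$
x_i\in\ee_iv_{i-1}\cdots v_1+\sum_{2\le j<i}\ee_jR\qquad(2\le i\le n).
$$
So $x_1,\dots,x_n$ is a basis, and $x_2,\dots,x_n$ span the same submodule as
$\ee_2,\dots,\ee_n$. Modulo this submodule, $PVx_n$ equals
$x_1bv_n\cdots v_1$. Thus in the new basis $PV$ is a companion matrix $C'$ with
$\de(C')=(-1)^{n-1}bv_n\cdots v_1=g'$.

The matrix $LP^{-1}$ is similar to $P^{-1}L$. If we reverse the order of the
standard basis, then $L$ becomes upper unitriangular and $P^{-1}$ takes the form
of~$P$ with $b^{-1}$ in place of~$b$. So the same computation gives a companion
matrix~$C$ with $\de(C)=(-1)^{n-1}b^{-1}=g$.
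\end{proof}

\begin{lm}\label{sr}
Suppose that $\GL(R)$ is dense in~$R$.

\emph{(A)} If $b_1w_1+\dots+b_mw_m=1$ in~$R$, then $w_1+\sum_{j\ge2}t_jw_j$ is
invertible for some $t_2,\dots,t_m\in R$.

\emph{(B)} For every $T\in\GL_n(R)$ there are $v_i$ such that
$T\approx(v_1,\dots,v_n)$.
\end{lm}
\begin{proof}
(A) Choose an invertible $b$ so close to $b_1$ that $bw_1+\sum_{j\ge2}b_jw_j$ is
invertible, and put $t_j:=b^{-1}b_j$.

(B) Apply Part~(A) to the first column of~$T$ and put
$E:=1+\sum_{j\ge2}t_jE_{1j}$. Since $E^{-1}\ee_1=\ee_1$, the $(1,1)$ entry of
$ETE^{-1}$ is invertible. Now use \eqref{schur} and induction.
\end{proof}

The following proposition says that one invertible off-diagonal entry allows us
to make all pivots but two trivial and still to keep a free parameter.

\begin{pr}\label{sweep}
Let $T\in\GL_n(R)$, $n\ge2$, and let $T_{21}$ be invertible. If $n\ge3$, suppose
in addition that one of the following conditions holds:
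\begin{enumerate}
\item[(a)] $\GL(R)$ is dense in~$R$;
\item[(b)] $n=3$ and $(T^{-1})_{21}$ is invertible.
\end{enumerate}
Then there is $d\in\GL(R)$ such that $T\approx(1,\dots,1,c_1,c_2)$ for every
factorization $d=c_1c_2$ in $\GL(R)$.
\end{pr}
\begin{proof}
Passing to the basis $\ee_1,T\ee_1,\ee_3,\dots,\ee_n$ we can assume that
$T\ee_1=\ee_2$. This change replaces $(T^{-1})_{21}$ by
$T_{21}^{-1}(T^{-1})_{21}$, so Condition~(b) is preserved. If $n=2$, then $T$ is
now a companion matrix and Lemma~\ref{comp} applies with $d=\de(T)$.

Let $n\ge3$ and $S:=T^{-1}$. We claim that $S_{21}$ can be assumed invertible.
Only Case~(a) needs an argument. Since $T_{11}=0$, we have
$\sum_{j\ge2}T_{1j}S_{j1}=1$. By Lemma~\ref{sr}(A), some element
$S_{21}+\sum_{j\ge3}t_jS_{j1}$ is invertible. The matrix
$F:=1+\sum_{j\ge3}t_jE_{2j}$ fixes $\ee_1$ and~$\ee_2$. Hence $FTF^{-1}$ still
sends $\ee_1$ to~$\ee_2$, and the element above is the $(2,1)$ entry of
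$FSF^{-1}$. The claim is proved.

Now put
$$
f:=S_{21}^{-1}(S_{23}-1),\qquad E:=1+E_{12}+fE_{13},\qquad T':=ETE^{-1}.
$$
Then $T'\ee_1=\ee_1+\ee_2$, so $T'_{11}=1$. Also
$(ESE^{-1})_{23}=S_{23}-S_{21}f=1$. Thus the matrix
$Y:=(T'^\sharp)^{-1}\in\GL_{n-1}(R)$ satisfies $Y_{12}=1$, and therefore
$Y\ee_2,\ee_2,\dots,\ee_{n-1}$ is a basis of $R^{n-1}$. In this basis
$T'^\sharp$ sends the first vector to the second, so its $(2,1)$ entry is~$1$.
The induction hypothesis applies to it (in Case~(b) its size is~$2$), and
\eqref{schur} completes the proof.
\end{proof}

\section{Triangular factorization in a factor}
\label{sec:LU}

In this section we prove the factorization theorem for non-thin elements. Here
and below $M$ is an infinite-dimensional factor.

We say that a projection is \emph{large} if it does not belong to~$J$. The
following facts are standard; see \cite{KR} and, for ideals, \cite{Wr58}. The
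ideal~$J$ is norm closed and $M/J$ is a simple $C^*$-algebra. In type
$\mathrm{II}_1$ all non-zero projections are large, and $\GL(M)$ is dense
in~$M$. In an infinite factor a projection is large if and only if it is
equivalent to~$1$. A large projection is the sum of $n$ equivalent large
projections for each $n\in\N$, and also of countably many when $M$ is infinite.
If $p$ is large, then $pMp$ is a factor of the same kind as~$M$ (type
$\mathrm{II}_1$ or infinite), and its large projections are large in~$M$.

Recall also \cite{FK52} that in type $\mathrm{II}_1$ the determinant is a
homomorphism $\GL(M)\to(0,\infty)$ and $\De(T)\le\|T\|$. For a block diagonal
element with blocks $T_i\in\GL(p_iMp_i)$ it equals
$\prod_i\De(T_i)^{\tau(p_i)}$, where $\De(T_i)$ is computed in $p_iMp_i$.

\begin{df}
An element of $\GL(M)$ is \emph{split} (with $k$ blocks) if it is similar
to~$LU$, where $L$ is lower and $U$ is upper unitriangular with respect to a
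decomposition $1=p_1+\dots+p_k$ into large projections.
\end{df}

\begin{thm}\label{LU}
Every non-thin element of $\SL(M)$ is split.
\end{thm}

We first show that any element of $\SL(M)$ is a product of twenty split
elements, then reduce twenty to two and finally, for non-thin elements, two to
one. We begin with two simple properties.

\begin{lm}\label{sour}
Let $T$ be split with respect to $p_1,\dots,p_k$. Choose a unital
$*$-subalgebra $\Mat_2(\CC)$ in each $p_iMp_i$, let $B_i$ be its element
$\diag(2^i,2^{-i})$, and put $B:=B_1+\dots+B_k$. Then $T=XY$, where $X$ is
similar to~$B$ and $Y$ is similar to~$B^{-1}$. In particular, $T$ is a
commutator.
\end{lm}
\begin{proof}
Write $LU=(LB)(B^{-1}U)$. By Rosenblum's theorem \cite{Ro56}, the map
$x\mapsto ax-xb$ is bijective on $pMq$ whenever $a\in pMp$ and $b\in qMq$ have
disjoint spectra. It follows, by induction on the number of blocks, that a block
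triangular matrix whose diagonal blocks have pairwise disjoint spectra is
similar to its diagonal part. So $LB$ is similar to~$B$ and $B^{-1}U$ is similar
to~$B^{-1}$. Finally, $X=AY^{-1}A^{-1}$ for some~$A$, whence $T=[A,Y^{-1}]$.
\end{proof}

In particular, unitriangular matrices belong to $\SL(M)$. So if $M=\Mat_n(R)$,
where $R$ is a corner of~$M$, then
\begin{equation}\label{det}
T\in\SL(M),\quad T\approx(v_1,\dots,v_n)\quad\Longrightarrow\quad
v_n\cdots v_1\in\SL(R).
\end{equation}

\begin{lm}\label{glue}
Let $M=\Mat_n(R)$ and $T\approx(v_1,\dots,v_n)$. If each $v_i$ is split in~$R$
with $k_i$ blocks, then $T$ is split with $k_1+\dots+k_n$ blocks.
\end{lm}
\begin{proof}
We can assume that $T=L\diag(v_i)U$. Write $v_i=g_iL_iU_ig_i^{-1}$ and put
$g:=\diag(g_i)$. Then
$$
g^{-1}Tg=\bigl(g^{-1}Lg\,\diag(L_i)\bigr)\bigl(\diag(U_i)\,g^{-1}Ug\bigr).
$$
The two factors are lower and upper unitriangular with respect to the
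decomposition obtained by listing the $n$ given decompositions one after
another.
\end{proof}

In an infinite factor invertible elements are not dense, and we use pure states
instead.

\begin{lm}\label{exc}
Let $M$ be infinite and let $\om$ be a pure state of~$M$ vanishing on~$J$. For
any finite $F\subset M$ and $\ep>0$ there is an isometry $v\in M$ such that
$\|v^*xv-\om(x)1\|\le\ep$ for all $x\in F$.
\end{lm}
\begin{proof}
Since $\om$ is pure, $\ker\om=N+N^*$, where $N=\{b:\om(b^*b)=0\}$
\cite[Proposition~3.13.6]{Pe79}. For $x\in F$ write $x-\om(x)1=b_x+c_x^*$ with
$b_x,c_x\in N$, and put $h:=\sum_{x}(b_x^*b_x+c_x^*c_x)$. Let $p$ be the
spectral projection of~$h$ for $[0,\ep^2/4]$. Then
$\|b_xp\|,\|c_xp\|\le\ep/2$, so $\|p(x-\om(x)1)p\|\le\ep$. Since
$1-p\le4\ep^{-2}h$ and $\om(h)=0$, we have $\om(p)=1$. Hence $p$ is large, and
we take an isometry~$v$ with $vv^*=p$.
\end{proof}

\begin{lm}\label{piv}
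For any $T\in\GL(M)$ and $n\in\N$ there is an identification $M=\Mat_n(R)$ under
which $T\approx(v_1,\dots,v_n)$ for some $v_i\in\GL(R)$.
\end{lm}
\begin{proof}
In type $\mathrm{II}_1$ this follows from Lemma~\ref{sr}(B). Let $M$ be infinite
and $n\ge2$. Since $T\notin J$, there is a pure state~$\om$ vanishing on~$J$
with $\om(T)\ne0$. By Lemma~\ref{exc}, $\|v^*Tv-\om(T)1\|<|\om(T)|$ for some
isometry~$v$. The inequality persists if we replace $v$ by $vs$, where $s$ is an
isometry with $1-ss^*$ large. Thus we get a projection~$p_1$ such that $p_1$ and
$1-p_1$ are large and $p_1Tp_1$ is invertible in $p_1Mp_1$. Repeat the argument
for the Schur complement in $(1-p_1)M(1-p_1)$. After $n-1$ steps we obtain a
factorization of the required form with respect to $n$ large projections, and
these are mutually equivalent.
\end{proof}

\begin{lm}\label{width}
Every element of $\SL(M)$ is a product of twenty split elements, each with at
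most three blocks.
\end{lm}
\begin{proof}
For $a\in\GL(qMq)$ put $\wh a:=a+1-q$. By a \emph{Whitehead element} we mean
$\wh a\,\wh b^{-1}$, where $b=vav^*$ for a partial isometry~$v$ such that
$v^*v=q$ is large, $vv^*\perp q$, and $1-q-vv^*$ is large or zero. The identity
$$
\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}=
\begin{pmatrix}1&0\\a^{-1}-1&1\end{pmatrix}
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\a-1&1\end{pmatrix}
\begin{pmatrix}1&-a^{-1}\\0&1\end{pmatrix}
$$
shows that a Whitehead element is a product of two split elements with at most
three blocks.

Let $T\in\SL(M)$. By Lemma~\ref{piv}, we can write $M=\Mat_2(R)$, $R=p_1Mp_1$,
so that $T$ is similar to
$$
L\diag(a,b)U=L\,\diag(ab,1)\,\diag(b^{-1},b)\,U.
$$
By \eqref{det}, $ba\in\SL(R)$, and hence $d_1:=ab\in\SL(R)$. Since $L$, $U$
and~$1$ are split, it suffices to write $\wh d_1$ as a product of at most eight
Whitehead elements. We will choose a decomposition $1-p_1=p_2+p_3+\cdots$ and
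elements $d_k\in\GL(p_kMp_k)$ and use the equality
\begin{equation}\label{tele}
\wh d_1=\diag(d_1,d_2^{-1},d_3,d_4^{-1},\dots)\,
\diag(1,d_2,d_3^{-1},d_4,\dots).
\end{equation}

If $M$ is infinite, take all $p_k$ large and let $d_k$ be copies of~$d_1$. Then
both factors in \eqref{tele} are Whitehead elements.

Let $M$ be of type $\mathrm{II}_1$. Take $p_k$ with $\tau(p_k)=2^{-k}$. We use
the submultiplicative weight $\ka(x):=\|x\|\,\|x^{-1}\|$ and construct
inductively $d_k\in\SL(p_kMp_k)$ with $\ka(d_k)\le\ka(d_1)$. Note that
$\De(d_k)=1$ implies $\|d_k^{\pm1}\|\ge1$ and so $\|d_k^{\pm1}\|\le\ka(d_1)$.

Let $d_k=uh$ be the polar decomposition in $p_kMp_k$. A maximal abelian
$*$-subalgebra containing~$u$ is diffuse. Hence $p_k=q_1+q_2$, where $q_1$
and~$q_2$ commute with~$u$ and have trace $2^{-k-1}$. Let $m$ be a median of the
spectral distribution of~$h$. Dividing, if necessary, the spectral projection
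for $\{m\}$, we write $p_k=q_3+q_4$, where $q_3$ and~$q_4$ commute with~$h$,
have trace $2^{-k-1}$, and $hq_3\le mq_3$, $hq_4\ge mq_4$. Put
$$
a_1:=uq_1,\quad a_2:=uq_2,\quad a_3:=hq_3,\quad a_4:=hq_4.
$$
Then $\wh d_k=\wh a_1\wh a_2\wh a_3\wh a_4$, $\ka(a_1)=\ka(a_2)=1$, and
$$
\ka(a_3)\,\ka(a_4)\le m\|h^{-1}\|\cdot m^{-1}\|h\|=\ka(d_k).
$$
Each $q_j$ is equivalent and orthogonal to $p_{k+1}$. Transfer $a_j$ by a
partial isometry to $b_j\in\GL(p_{k+1}Mp_{k+1})$ and put
$$
W_{k,j}:=\wh a_j\wh b_j^{-1},\qquad d_{k+1}:=b_4b_3b_2b_1.
$$
Then $\ka(d_{k+1})\le\ka(d_k)$ and
$W_{k,1}W_{k,2}W_{k,3}W_{k,4}=\wh d_k\wh d_{k+1}^{-1}$. The last equality
implies $\De(d_{k+1})=1$, and the induction step is complete.

We have $\|W_{k,j}^{\pm1}\|\le\ka(d_1)$, and $W_{k,j}-1$ is supported under
$p_k+p_{k+1}$. So for fixed~$j$ the elements $W_{k,j}$ with odd~$k$ combine into
a bounded invertible direct sum, which is again a Whitehead element. The same is
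true for even~$k$. Thus each factor in \eqref{tele} is a product of four
Whitehead elements.
\end{proof}

\begin{pr}\label{two}
Every element of $\SL(M)$ is a product of two split elements, each with at most
thirty blocks.
\end{pr}
\begin{proof}
Let $T\in\SL(M)$. By Lemma~\ref{piv}, $M=\Mat_{10}(R)$ and
$T\approx(v_1,\dots,v_{10})$. By \eqref{det} and Lemma~\ref{width} applied
to~$R$, we have $v_{10}\cdots v_1=gg'$, where each of $g$ and~$g'$ is a product
of ten split elements with at most three blocks. Lemma~\ref{twocomp} gives
$T=XX'$. By Lemma~\ref{comp}, the ten factors of~$g$ can be taken as pivots
of~$X$ and those of~$g'$ as pivots of~$X'$. It remains to apply
Lemma~\ref{glue}.
\end{proof}

So far we have not used the assumption that $T$ is not thin.

\begin{lm}\label{offdiag}
If $T\in\GL(M)$ is not thin, then there is an identification $M=\Mat_n(R)$ under
which $T$ satisfies the hypotheses of Proposition~\ref{sweep}.
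\end{lm}
\begin{proof}
(1) Let $M$ be of type $\mathrm{II}_1$. Since $T$ is not central, there is a
projection~$p$ with $x:=(1-p)Tp\ne0$. Then $x$ is bounded below on the range of
some non-zero spectral projection $q\le p$ of~$|x|$. Choose $p_1\le q$ with
$\tau(p_1)=1/n$ for some $n\ge2$, and let $xp_1=w|xp_1|$ be the polar
decomposition. Then $w^*w=p_1$, $ww^*\le1-p$, and $w^*Tp_1=|xp_1|$ is invertible
in $R:=p_1Mp_1$. Extend $E_{11}:=p_1$ and $E_{21}:=w$ to a system of $n\times n$
matrix units. Then $T_{21}$ is invertible and Condition~(a) holds.

(2) Let $M$ be infinite. Take an irreducible representation~$\pi$ of~$M$
vanishing on~$J$. Its kernel is~$J$, so $\pi(T)$ is not a scalar. Choose a unit
vector~$\xi$ that is not an eigenvector of $\pi(T)$, and hence not of
$\pi(T)^{-1}$. There is a unit vector $\eta\perp\xi$ such that both numbers
$\alpha_\pm:=\langle\pi(T)^{\pm1}\xi,\eta\rangle$ are non-zero. By Kadison's
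transitivity theorem, $\eta=\pi(u)\xi$ for a unitary $u\in M$. The pure state
$\om:=\langle\pi(\cdot)\xi,\xi\rangle$ vanishes on~$J$ and satisfies $\om(u)=0$
and $\om(u^*T^{\pm1})=\alpha_\pm$.

Fix $\ep\in(0,1/2)$ such that $\ep(1+\|T^{\pm1}\|)<|\alpha_\pm|$ for both signs.
Let $v$ be given by Lemma~\ref{exc} for $F=\{u,u^*T,u^*T^{-1}\}$. Take
isometries $s,s'\in M$ with orthogonal ranges and put
$$
v_1:=vs,\qquad y:=(1-v_1v_1^*)uv_1.
$$
Then $\|y-uv_1\|\le\ep$, so $|y|\ge1-\ep$. Hence $v_2:=y|y|^{-1}$ is an isometry
and $v_1^*v_2=0$. Moreover,
$$
\|y^*T^{\pm1}v_1-\alpha_\pm1\|\le\ep(1+\|T^{\pm1}\|)<|\alpha_\pm|,
$$
and therefore both elements $v_2^*T^{\pm1}v_1$ are invertible.

We claim that $r:=1-v_1v_1^*-v_2v_2^*$ is large. Indeed, the isometry $w:=vs'$
satisfies $v_1^*w=0$ and $y^*w=s^*(v^*u^*v)s'$. Thus
$\|v_2^*w\|\le\ep/(1-\ep)<1$, so $w^*rw$ is invertible and $r\notin J$. Write
$r=v_3v_3^*$ for an isometry~$v_3$. The map $x\mapsto(v_i^*xv_j)$ identifies $M$
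with $\Mat_3(M)$. Under this identification $T_{21}$ is invertible and
Condition~(b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LU}]
Let $T\in\SL(M)$ be non-thin. By Lemma~\ref{offdiag} and
Proposition~\ref{sweep}, we have $M=\Mat_n(R)$, and there is $d\in\GL(R)$ such
that
\begin{equation}\label{last}
T\approx(1,\dots,1,c_1,c_2)\qquad\text{whenever $d=c_1c_2$.}
\end{equation}
Taking $c_1=1$ we see from \eqref{det} that $d\in\SL(R)$. By
Proposition~\ref{two} applied to~$R$, we can choose both $c_1$ and $c_2$ split.
Then $T$ is split by Lemma~\ref{glue}.
\end{proof}

\section{Commutators and products of involutions}
\label{sec:main}

In this section we treat thin elements and then prove the two main theorems. The
model is a pair of unitaries with $VUV^{-1}=\la U$. By Corollary~\ref{nec}, no
bounded model of this kind exists unless $|\la|=1$.

\begin{pr}\label{thin}
Let $T\in\GL(M)$ and $T-\la\in J$, where $|\la|=1$. Then there is a unitary
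$U\in M$ such that $U$ is a product of two involutions and $TU$ is similar
to~$U$.
\end{pr}

We need a lemma, which places an element of~$J$ almost entirely in one block.

\begin{lm}\label{loc}
Let $M$ be infinite, $K\in J$ and $\ep>0$. Then there are large projections
$p_n$, $n\in\Z$, with sum~$1$ such that
$\sum_{(i,j)\ne(0,0)}\|p_iKp_j\|\le\ep$.
\end{lm}
\begin{proof}
Put $\ep_n:=2^{-|n|}\ep/16$ and let $q_n$ be the spectral projection of
$K^*K+KK^*$ for $[0,\ep_n^2]$. Then $1-q_n\in J$ and
$\|Kq_n\|,\|q_nK\|\le\ep_n$. If $r$ is large, then so is $r\wedge q_n$, because
$r-r\wedge q_n$ is equivalent to $r\vee q_n-q_n\le1-q_n$.

Enumerate $\Z$ and choose mutually orthogonal large projections $p'_n\le q_n$
one at a time. Namely, if the complement~$r$ of those already chosen is large,
divide $r\wedge q_n$ into two large projections and take one of them as~$p_n'$;
the new complement is again large. Put $p_n:=p'_n$ for $n\ne0$ and
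$p_0:=1-\sum_{n\ne0}p_n\ge p_0'$.

For $m\ge1$ there are $8m$ pairs $(i,j)$ with $\max\{|i|,|j|\}=m$, and
$\|p_iKp_j\|\le\ep_m$ for each of them. Finally, $\sum_{m\ge1}8m\ep_m=\ep$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thin}]
In both cases we use unitaries $U,V,F\in M$ such that
\begin{equation}\label{UVF}
VUV^{-1}=\la U,\qquad F^2=1,\qquad FUF=U^{-1}.
\end{equation}
Note that $U=(UF)F$ is then a product of two involutions.

(1) Let $M$ be of type $\mathrm{II}_1$. Then $T=\la$, so it suffices to satisfy
\eqref{UVF}. Let $G$ be the group of transformations of the circle~$\TT$
generated by the rotation by~$\la$, an irrational rotation and the complex
conjugation. It is countable and amenable, and it acts ergodically and
essentially freely, preserving the Lebesgue measure. By Connes' theorem
\cite{Co76}, $L^\infty(\TT)\rtimes G$ is the hyperfinite $\mathrm{II}_1$ factor,
which embeds unitally in~$M$. Take the coordinate function for~$U$, and the
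unitaries implementing a suitable rotation and the conjugation for $V$ and~$F$.

(2) Let $M$ be infinite. Put $N:=\la^{-1}T=1+K$, where $K\in J$. Since $N$
equals~$1$ modulo~$J$, we have $\|N^{\pm1}\|\ge1$. Apply Lemma~\ref{loc} with
$\ep:=(6\|N\|\,\|N^{-1}\|)^{-1}$ and choose matrix units $E_{ij}$ ($i,j\in\Z$)
with $E_{nn}=p_n$. The unitaries
$$
U:=\sum_nE_{n+1,n},\qquad V:=\sum_n\la^nE_{nn},\qquad F:=\sum_nE_{-n,n}
$$
satisfy \eqref{UVF}. Write $\|X\|_1:=\sum_{i,j}\|p_iXp_j\|$ and note that
$\|X\|\le\|X\|_1$.

Put $d:=p_0Np_0$ and $D:=d+1-p_0$. Then $\|N-D\|_1\le\ep$. Hence $D$ is
invertible, $\|D^{-1}\|\le2\|N^{-1}\|$, and clearly $\|D\|\le\|N\|$. Let $W$ be
the diagonal matrix whose $n$th entry is $d$ for $n\ge0$ and $1$ for $n<0$. Then
$\|W^{\pm1}\|=\|D^{\pm1}\|$ and $WUW^{-1}=DU$. Therefore
$$
W^{-1}(NU)W=U+Q,\qquad\text{where $Q:=W^{-1}(N-D)UW$.}
$$
Since $W$ is diagonal and $U$ only shifts the columns,
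$\|Q\|_1\le2\|N\|\,\|N^{-1}\|\,\ep=1/3$. By Proposition~\ref{fried} in the
Appendix, $U+Q$ is similar to~$U$. Thus $TU=\la NU$ is similar to $\la U$, and
$\la U=VUV^{-1}$.
\end{proof}

\begin{pr}\label{four}
Every non-thin $T\in\SL(M)$ is a commutator and a product of two unipotents. It
is also a product of four involutions, of four $2$-unipotents, and of four
positive invertible elements.
\end{pr}
\begin{proof}
By Theorem~\ref{LU}, $T$ is split, so it is a product of two unipotents. By
Lemma~\ref{sour}, it is a commutator and $T=XY$, where $X$ is similar to~$B$ and
$Y$ to~$B^{-1}$. Since $B^{-1}$ is similar to~$B$, it suffices to write an
arbitrary element $gBg^{-1}$ as a product of two factors of each of the last
three kinds.

For positive factors we use $gBg^{-1}=(gBg^*)(gg^*)^{-1}$. The other two classes
are invariant under similarity and finite direct sums, so we only have to
consider $\diag(t,t^{-1})\in\Mat_2(\CC)$ with $t>1$. This matrix equals the
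first of the products
$$
\begin{pmatrix}0&t\\t^{-1}&0\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix},
\qquad
\begin{pmatrix}1&t+t^{-1}-2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
$$
and is similar to the second, which has trace $t+t^{-1}$ and determinant~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Each of (i) and (ii) implies~(iii). In type $\mathrm{II}_1$ this holds because
$\De$ is a homomorphism to a torsion-free abelian group. For an infinite factor
we apply Corollary~\ref{nec} to the Banach algebra $M/J$.

Suppose that (iii) holds. Then $T\in\SL(M)$. If $T$ is not thin, (i) and~(ii)
follow from Proposition~\ref{four}. Otherwise $T-\la\in J$ for some~$\la$, and
(iii) gives $|\la|=1$. By Proposition~\ref{thin}, $TU=AUA^{-1}$ for some
$A\in\GL(M)$. So $T=(AUA^{-1})U^{-1}$ is a commutator and a product of four
involutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
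Every element of $\GL(M)$ is a positive multiple of an element of $\SL(M)$.
Hence, by Proposition~\ref{four}, every non-thin element of $\GL(M)$ is a
product of four positive invertible elements. Since $1$ belongs to all the
classes in question, only thin~$T$ remain to be considered in Parts (A) and~(B).

Fix a unital $*$-subalgebra $\Mat_2(\CC)$ of~$M$; it embeds in $M/J$. Let $Z$ be
a non-scalar invertible matrix in it that is positive, an involution or a
$2$-unipotent, according to the factorization required. In the last two cases
$Z\in\SL(M)$. Since $T$ is a non-zero scalar modulo~$J$, the element $TZ^{-1}$
is not thin. Factorizing it and writing $T=(TZ^{-1})Z$ we obtain (A) and~(B).

Part~(C) follows from Examples~\ref{ex1} and~\ref{ex2} below.
\end{proof}

In an infinite factor one similarity class serves all non-thin elements at once.

\begin{co}
If $M$ is infinite, then there is a positive invertible $B\in M$ with finite
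spectrum such that every non-thin invertible element is a product of two
elements similar to~$B$.
\end{co}
\begin{proof}
In this case $n=3$ in \eqref{last}. So, by Proposition~\ref{two} and
Lemma~\ref{glue}, a non-thin invertible element is split with at most $61$
blocks. Subdividing a block we can make this number exactly~$61$. Then the
element~$B$ in Lemma~\ref{sour} has eigenvalues $2^{\pm1},\dots,2^{\pm61}$ and
all its eigenprojections are equivalent to~$1$. This determines $B$ up to
unitary equivalence.
\end{proof}

\begin{co}
An invertible element of the Calkin algebra is a commutator if and only if it
has index~$0$ and is not a scalar of modulus different from~$1$.
\end{co}
\begin{proof}
The conditions are necessary by the additivity of the index and
Corollary~\ref{nec}. Conversely, an element of index~$0$ lifts to an invertible
operator, to which Theorem~\ref{main1} applies.
\end{proof}

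\section{Examples}
\label{sec:exm}

Here we check that the numbers of factors obtained above are exact. Scalars
suffice for this purpose, and the spectral arguments are the familiar ones;
cf.~\cite{HK58,Wu89}.

\begin{exm}\label{ex1}
Let $-1=XY$ in~$M$. Then $X=-Y^{-1}$, so the spectra of $X$ and~$Y$ cannot both
lie in $(0,\infty)$. A unipotent has spectrum~$\{1\}$, and a product of two
positive invertible elements is similar to a positive element. Hence $-1$ is
neither a product of two unipotents nor a product of four positive invertible
elements.
\end{exm}

\begin{exm}\label{ex2}
Let $M$ be infinite, so that $2\in\SL(M)$. By Corollary~\ref{nec}, $2$ is not a
product of four involutions. We claim that it is not a product of four
$2$-unipotents either.

Let $X=(1+a)(1+b)$ with $a^2=b^2=0$. For $z\ne0,1$ and $\mu:=1-z$ we have
$$
X-z=(1+a)(\mu+za+b)=\mu^{-1}(1+a)(\mu+za)\,(1-z\mu^{-2}ab)\,(\mu+b).
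$$
Thus $z$ is in the spectrum of~$X$ if and only if $z+z^{-1}-2$ is in the
spectrum of~$ab$. So the spectrum of~$X$ is invariant under $z\mapsto z^{-1}$,
and the spectral radii satisfy $\rho(X)=\rho(X^{-1})$. If $Y$ is another such
product and $XY=2$, then $\rho(X)=2\rho(Y)$ and $\rho(Y)=2\rho(X)$, which is
impossible.
\end{exm}

\begin{exm}
In type $\mathrm{II}_1$ four involutions suffice for all of $\SL(M)$ by
Theorem~\ref{main1}, but three do not. Indeed, if $\la=S_1S_2S_3$, then
$S_1S_2=\la S_3$ is similar to its inverse and has spectrum in $\{\la,-\la\}$.
Hence $\la^4=1$, which fails for $\la=e^{2\pi i/3}\in\SL(M)$.
\end{exm}

\section{Appendix. Perturbations of the bilateral shift}

Let $E_{ij}$ ($i,j\in\Z$) be matrix units in a von Neumann algebra~$M$ such that
the projections $p_n:=E_{nn}$ have sum~$1$. Put $U:=\sum_nE_{n+1,n}$ and denote
by~$\mathcal L$ the Banach space of all $X\in M$ with
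$\|X\|_1:=\sum_{i,j}\|p_iXp_j\|<\infty$. The following result is an
operator-valued instance of the Friedrichs method; cf.~\cite{Fr65}.

\begin{pr}\label{fried}
If $\|Q\|_1\le1/3$, then $U+Q$ is similar to~$U$ in~$M$.
\end{pr}
\begin{proof}
For $X\in p_iMp_j$ put
$$
\Ga(X):=\sum_{m\ge0}U^mXU^{-m-1}.
$$
The $m$th term belongs to $p_{i+m}Mp_{j+m+1}$. So the series converges strongly,
$\|\Ga(X)\|=\|X\|$ and $\Ga(X)U-U\Ga(X)=X$. Moreover, for $Y\in p_kMp_l$ the
product $Y\Ga(X)$ has at most one non-zero entry. Summing over the entries we
extend $\Ga$ to a linear map $\mathcal L\to M$ such that
$$
\|\Ga(X)\|\le\|X\|_1,\qquad\Ga(X)U-U\Ga(X)=X,\qquad
\|Y\Ga(X)\|_1\le\|Y\|_1\|X\|_1
$$
for all $X,Y\in\mathcal L$.

Hence $X\mapsto Q+Q\Ga(X)$ is a strict contraction of~$\mathcal L$, and its
fixed point~$X$ satisfies $\|X\|_1\le1/2$. Then $1+\Ga(X)$ is invertible and
$$
(U+Q)(1+\Ga(X))=U+U\Ga(X)+X=(1+\Ga(X))U.\qedhere
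$$
\end{proof}

\end{document}
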